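# ON CONVEX CURVES THAT CUT EQUAL CHORDS FROM THE TANGENTS TO A CIRCLE

Claude

*Autonomous unpublished manuscript*

**1.** In a paper of 2001 on the determination of convex bodies by their sections,[1] J. A. Barker and D. G. Larman put the following question. Two convex bodies contain the same ball in their interiors, and every hyperplane tangent to the ball meets them in sections of equal volume. Must the bodies coincide? In the plane, this asks whether a convex curve is determined by the lengths of the chords that it cuts from the tangents to an interior circle.

The published results known to me are all affirmative. Uniqueness holds in the plane when one body is a disc concentric with the given one, as Santaló[2] and Barker and Larman showed. It holds among polygons, and more generally among polytopes.[3] It also holds when more is measured: along the tangents to two suitably placed interior curves, or, locally, along the tangents to a moving interior body.[4] I know of no published answer to the original question in the plane.

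The answer turns out to be negative, even for analytic curves. We shall prove the following.

*There exist two plane convex bodies, symmetric about the origin, bounded by real-analytic curves of positive curvature and containing the unit disc in their interiors, such that every tangent to the unit circle meets them in chords of the same length, although their areas are different. For any $R>1$ and any $k$, both curves can be taken arbitrarily close in $C^k$ to the circle of radius $R$ about the origin.*

The method is the one by which Lyapunov proved the convergence of Hill's lunar series.[5] His small quantity $m$ occurred both in the linear part of the equations and as a factor of the disturbing terms. He left the first occurrence untouched, replaced the second by an independent parameter $\lambda$, and majorized the series in $\lambda$ by the root of an algebraic equation. He also sharpened the majorant by computing the first terms exactly.

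We use all three devices. Our small quantity is the distance $\varepsilon$ between the curves. It enters the arguments of the unknown functions, so that an expansion in $\varepsilon$ loses derivatives at every step. We therefore compute only three terms of that expansion, and thereafter expand in $\lambda$. The main new step is the solution of the linear equation in no. 5. The other ideas that I have borrowed are named in a note.[6]

---

[1] J. A. Barker and D. G. Larman, Determination of convex bodies by certain sets of sectional volumes, Discrete Math. 241 (2001), 79–96.

[2] L. A. Santaló, Two characteristic properties of circles on a spherical surface, Math. Notae 11 (1951).

[3] G. Xiong, Y.-W. Ma and W.-S. Cheung, Determination of convex bodies from Γ-section functions, J. Shanghai Univ. 12 (2008); V. Yaskin, Unique determination of convex polytopes by non-central sections, Math. Ann. 349 (2011).

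[4] V. Yaskin and N. Zhang, Non-central sections of convex bodies (2017); E. Makai Jr. and H. Martini, Unique local determination of convex bodies, Acta Math. Hungar. 150 (2016).

[5] A. M. Lyapunov, On the series proposed by Hill for the representation of the motion of the Moon (1896); English translation by T. S. Ligon, arXiv, 2020.

[6] The comparison of two bodies by iterating their chords is due, for lines through fixed points, to Falconer and Gardner (1983). The addition of a constant which an area argument afterwards shows to be zero comes from the work of Moser and Rüssmann on invariant curves. The displacement of poles goes back to Runge. The gain of analyticity under expanding maps is familiar from Ruelle's transfer operators. No theorem of these authors is needed below.

---

**2.** Put $e(\theta)=(\cos\theta,\sin\theta)$. Let $K$ be a smooth convex body containing the unit disc in its interior. The tangent at $e(\theta)$ meets its boundary in two points
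$$e(\theta)+a(\theta)e'(\theta),\qquad e(\theta)-b(\theta)e'(\theta),$$
with $a,b>0$, and the chord has length $a+b$.

From the first point there is a second tangent to the circle, of the same length. It touches at $e(T\theta)$, where
$$T\theta=\theta+2\arctan a(\theta),\qquad b(T\theta)=a(\theta). \tag{1}$$
The map $T$ is a diffeomorphism of the circle, and $a$ determines both $K$ and $b$. If the boundary has positive curvature, then every function close to $a$ in $C^2$ also defines such a body.

Since the map $(\theta,t)\mapsto e+te'$ has Jacobian of modulus $t$,
$$\operatorname{area}K=\pi+\frac12\int_0^{2\pi}a^2\,d\theta. \tag{2}$$

The shear $(\theta,t)\mapsto(\theta+2\arctan t,\,t)$ preserves $d\theta\,dt$. It carries the region under the graph of $a$ onto the region under the graph of $b$. Hence, for any two bodies,
$$\int_0^{2\pi}|a_1-a_2|\,d\theta=\int_0^{2\pi}|b_1-b_2|\,d\theta. \tag{3}$$

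Let $a$ depend on a parameter, and denote differentiation with respect to it by a dot. Then (1) gives
$$b'(T\theta)\,T'=a',\qquad \dot b(T\theta)+b'(T\theta)\frac{2\dot a}{1+a^2}=\dot a,\qquad T'=1+\frac{2a'}{1+a^2},$$
and therefore $\dot b(T\theta)\,T'(\theta)=\dot a(\theta)$.

It is thus natural to work with the differentials $a\,d\theta$ and $b\,d\theta$. If $\theta=\Theta(x)$ is a change of variable, we call $a(\Theta(x))\Theta'(x)$ the *density* of $a$ in the variable $x$. For a map $T$, written in the same variable, define $T_*u$ by
$$(T_*u)(Tx)\,T'(x)=u(x).$$
Let $\alpha$ be the density of $a$, and $B(\alpha)$ that of $b$. The chord then has density $\alpha+B(\alpha)$, and in every variable
$$\frac{d}{ds}B(\alpha+su)\Big|_{s=0}=T_*u. \tag{4}$$

**3.** We next choose the curve from which both solutions will branch. Take an even number $n$ and an odd number $l$ with $0<l<n$, and put
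$$\omega=\frac{\pi}{n},\qquad \beta=\frac{l\pi}{2n}.$$
The numbers $1/\cos\beta$ so obtained are dense in $(1,\infty)$.

All functions will have period $2\omega$. Since $n$ is even, the corresponding curves are symmetric about the origin. Write
$$Pu(x)=u(x+\omega)=u(x-2\beta).$$
Each function splits as $u=u_++u_-$, where $Pu_\pm=\pm u_\pm$. If $Pu=-u$, we call $u$ *alternating*. Such a function has the alternating primitive $-\frac12\int_x^{x+\omega}u$.

Let $p$ be a real-analytic alternating function with $|p'|<1$ and $0<\beta+p<\pi/2$. Let $\Gamma$ be the curve whose radius at polar angle $x$ is $1/\cos(\beta+p(x))$, and suppose that it has positive curvature. The tangents from this point of $\Gamma$ touch the unit circle at the angles $x\mp(\beta+p(x))$. If we put
$$\Theta(x)=x-\beta-p(x),$$
these angles are $\Theta(x)$ and $\Theta(x+2\beta)$. Thus, in the variable $x$, the curve $\Gamma$ has
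$$Tx=x+2\beta,\qquad T_*=P,\qquad \alpha_0=\Theta'\tan(\beta+p).$$

By (1), adding $sv$ to $\alpha_0$ adds $s\kappa v+O(s^2)$ to $Tx$, where
$$\kappa=\frac{2\cos^2(\beta+p)}{\Theta'(x)\,\Theta'(x+2\beta)}=\frac{2\cos^2(\beta+p)}{1-p'^2}.$$
We also note that, for any analytic $\phi$ and $u$,
$$Tx=x+2\beta+s\phi(x)+O(s^2)\quad\text{implies}\quad T_*u=P\big[u-s(\phi u)'\big]+O(s^2). \tag{5}$$

By (4), an alternating change of $\alpha_0$ leaves the chords unaltered to the first order. We choose the change
$$f=(1-p'^2)\sin\Big(nx+\frac\pi4\Big),$$
and put $w=\kappa f$. The two parts of $w$ are
$$w_-=(1+\cos2\beta\cos2p)\sin\Big(nx+\frac\pi4\Big),\qquad w_+=-\sin2\beta\,\sin2p\,\sin\Big(nx+\frac\pi4\Big). \tag{6}$$

Two conditions will be imposed on $p$:

(I) $w_+'$ and $w_-'$ have no common real zero;

(II) $\displaystyle\int_0^{2\pi}f\tan(\beta+p)\,dx\neq0$.

All the requirements are met by $p=\delta\cos nx$ with small $\delta>0$. Indeed, as $\delta\to0$, uniformly in $x$,
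$$w_-'\to2n\cos^2\!\beta\,\cos\Big(nx+\frac\pi4\Big),\qquad \frac{w_+'}{\delta}\to-2n\sin2\beta\,\cos\Big(2nx+\frac\pi4\Big).$$
Where the first cosine vanishes, the second equals $-1/\sqrt2$. This proves (I). The integral in (II) equals
$$\frac{\pi\delta}{\sqrt2\,\cos^2\beta}+O(\delta^2).$$

From now on $p$ is fixed. The letter $C$ and the symbol $O$ refer to bounds independent of $\varepsilon$.

**4.** Consider first the linear equation
$$(1+P)q-P(wv)'-\nu f=s, \tag{7}$$
where $s$ is a given analytic function, and the functions $q,v$ and the number $\nu$ are unknown. If we require $Pq=q$ and $Pv=v$, it splits into
$$(w_-v)'-\nu f=s_-,\qquad 2q-(w_+v)'=s_+.$$

Let $S$ and $F$ be the alternating primitives of $s_-$ and $f$. The real zeros of $w_-$ are simple, and are the points $x_0+k\omega$, where $x_0=-\pi/4n$. Since $f>0$ between $x_0$ and $x_0+\omega$, we have $F(x_0)\ne0$. Hence (7) is solved by
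$$\nu=-\frac{S(x_0)}{F(x_0)},\qquad v=\frac{S+\nu F}{w_-},\qquad q=\frac{s_++(w_+v)'}{2}. \tag{8}$$
The numerator of $v$ vanishes at all the points $x_0+k\omega$, so $v$ and $q$ are analytic. They depend linearly on $s$, and are real when $s$ is real.

We can now find the first terms of the solution. Put
$$\alpha_1=m+\varepsilon q,\qquad\alpha_2=m-\varepsilon q,$$
$$m=\alpha_0+\varepsilon^2m_1+\varepsilon^4m_2,\qquad q=f+\varepsilon^2q_1+\varepsilon^4q_2,\qquad \nu=\varepsilon^2\nu_1+\varepsilon^4\nu_2,$$
and consider the expression
$$\alpha_1+B(\alpha_1)-\alpha_2-B(\alpha_2)-2\varepsilon\nu f. \tag{9}$$
It is holomorphic in $(x,\varepsilon)$ for $x$ near the real axis and $\varepsilon$ small, and it is odd in $\varepsilon$. The coefficient of $\varepsilon$ is $2(f+Pf)=0$. By (4) and (5), the coefficient of $\varepsilon^{2k+1}$, for $k=1,2$, is
$$2\big[(1+P)q_k-P(wm_k)'-\nu_kf\big]$$
plus an analytic function determined by the terms of lower index. Using (8) twice, we make (9) equal to $O(\varepsilon^7)$ in a fixed strip about the real axis.

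Let $T_1,T_2$ be the maps (1) belonging to $\alpha_1,\alpha_2$. In the variable $x$ they are $x+2\beta\pm\varepsilon w+O(\varepsilon^2)$. We shall change the variable so that at every point at least one of them expands.

The product $w_+'w_-'$ is alternating. Choose $\tau>0$ with $\tau\max|w'|<4$, and let $c$ be the alternating primitive of $-\tau w_+'w_-'$. By (I), on the real axis,
$$c'+|w'|=\frac\tau4(w_+'-w_-')^2+|w'|\Big(1-\frac\tau4|w'|\Big)\ge\gamma \tag{10}$$
for some $\gamma>0$. Introduce $\xi$ by $x=\xi+\frac12\varepsilon c(\xi)$. Since $c(\xi+2\beta)=-c(\xi)$, the maps become
$$T_1\xi=\xi+2\beta+\varepsilon(c+w)+O(\varepsilon^2),\qquad T_2\xi=\xi+2\beta+\varepsilon(c-w)+O(\varepsilon^2). \tag{11}$$

Henceforth densities refer to $\xi$, and $\Theta$ denotes $\theta$ as a function of $\xi$. Write $f\,dx=h\,d\xi$, so that $h=f+O(\varepsilon)$. What we have obtained is
$$\alpha_1+B(\alpha_1)-\alpha_2-B(\alpha_2)-2\varepsilon\nu h=\varepsilon^7g,\qquad g=O(1). \tag{12}$$

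Fix $\rho>0$ so small that, for small $\varepsilon>0$, the following hold in the strip $|\operatorname{Im}\xi|\le6\rho$. All the functions introduced, including $\arctan a_j$, are holomorphic and uniformly bounded. The map $\Theta$ is univalent with derivative bounded away from zero. The function $w_-$ has only real zeros.

For real $\xi$ and real $t$ with $|t|\le3\rho$, formula (11) gives
$$\operatorname{Im}T_{1,2}(\xi+it)=t+\varepsilon t\big[c'(\xi)\pm w'(\xi)+O(t^2)+O(\varepsilon)\big].$$
After diminishing $\rho$, if necessary, (10) shows that the bracket is at least $\gamma/2$ for one of the two signs. Thus, with $\sigma=\gamma\rho\varepsilon/4$,
$$\max_{j=1,2}|\operatorname{Im}T_j\zeta|\ge|\operatorname{Im}\zeta|+2\sigma\qquad\text{whenever}\quad\rho\le|\operatorname{Im}\zeta|\le3\rho. \tag{13}$$

**5.** For a function of period $2\omega$, continuous in the strip $|\operatorname{Im}\xi|\le r$ and holomorphic inside it, let $\|\cdot\|_r$ denote the maximum of its modulus. These functions form a Banach space.

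We shall show that, for small $\varepsilon>0$, *the equation*
$$(1+T_{1*})u_1+(1+T_{2*})u_2-\mu h=y, \tag{14}$$
*considered on the real axis, has a solution $(u_1,u_2,\mu)$ which depends linearly on $y$, is real when $y$ is real, and satisfies*
$$\|T_{j*}u_j\|_{\rho+\sigma}\le C\varepsilon^{-2}\|y\|_\rho,\qquad|\mu|\le C\|y\|_\rho. \tag{15}$$
What matters is that the strip on the left of (15) is wider than the strip on the right.

Put
$$\chi_\zeta(\xi)=\frac n2\cot\frac{n(\zeta-\xi)}2.$$
By Cauchy's formula, for $|\operatorname{Im}\xi|<\rho$,
$$y(\xi)=\frac1{2\pi i}\left(\int_{-i\rho}^{2\omega-i\rho}-\int_{i\rho}^{2\omega+i\rho}\right)y(\zeta)\chi_\zeta(\xi)\,d\zeta. \tag{16}$$
We therefore begin with a single function $\chi_\zeta$.

For $|\operatorname{Im}\zeta|\le3\rho$, the functions $T_{j*}\chi_\zeta$ and $\chi_{T_j\zeta}$ have the same simple poles and the same residues in the strip $|\operatorname{Im}\xi|\le5\rho$. On the boundary of that strip each differs from $\chi_{\zeta+2\beta}$ by $O(\varepsilon)$. The maximum principle gives
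$$T_{j*}\chi_\zeta=\chi_{T_j\zeta}+r,\qquad\|r\|_{5\rho}\le C\varepsilon. \tag{17}$$

Now let $|\operatorname{Im}\zeta|=\rho$. Define $\zeta_0=\zeta$ and $\zeta_{k+1}=T_{j_k}\zeta_k$, where $j_k$ is the index that makes $|\operatorname{Im}\zeta_{k+1}|$ larger. In case of equality take $j_k=1$. Stop at the first index $M$ for which $|\operatorname{Im}\zeta_M|\ge3\rho$. By (13),
$$M\le C/\varepsilon,\qquad|\operatorname{Im}\zeta_k|\ge\rho+2\sigma\quad(1\le k\le M).$$
Put
$$u_j^\zeta=\sum_{k<M,\ j_k=j}(-1)^k\chi_{\zeta_k},\qquad j=1,2.$$
By (17), with remainders $r_k$,
$$(1+T_{1*})u_1^\zeta+(1+T_{2*})u_2^\zeta=\sum_{k<M}(-1)^k\big(\chi_{\zeta_k}+\chi_{\zeta_{k+1}}+r_k\big)=\chi_\zeta+s^\zeta,$$
where
$$s^\zeta=-(-1)^M\chi_{\zeta_M}+\sum_{k<M}(-1)^kr_k.$$
The pole $\zeta_M$ lies at distance at least $\rho$ from the strip $|\operatorname{Im}\xi|\le2\rho$, and $M\varepsilon\le C$. Hence $\|s^\zeta\|_{2\rho}\le C$.

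Moreover, $T_{j*}u_j^\zeta$ is a sum of at most $M$ terms $\pm(\chi_{\zeta_{k+1}}+r_k)$. Their poles lie at distance at least $\sigma$ from the strip $|\operatorname{Im}\xi|\le\rho+\sigma$. Consequently
$$\|T_{j*}u_j^\zeta\|_{\rho+\sigma}\le CM/\sigma\le C\varepsilon^{-2}.$$

The indices $j_k$ and $M$ are Borel functions of $\zeta$, so we may integrate as in (16). We obtain functions $\hat u_1,\hat u_2,s$, linear in $y$, with
$$(1+T_{1*})\hat u_1+(1+T_{2*})\hat u_2=y+s,\qquad\|s\|_{2\rho}\le C\|y\|_\rho,$$
and the functions $\hat u_j$ obey the bound (15).

The remainder $s$ is not small, but it is holomorphic in a strip twice as wide as that of $y$. We can therefore remove its principal part by means of no. 4. Let $(q,v,\mu)$ now denote the solution (8) of equation (7) with right side $-s$. The maximum principle and Cauchy's inequality give
$$\|q\|_{3\rho/2}+\|v\|_{3\rho/2}+|\mu|\le C\|y\|_\rho.$$
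Put
$$\check u_1=\frac q2+\frac v{2\varepsilon},\qquad\check u_2=\frac q2-\frac v{2\varepsilon}.$$
Then $\check u_1+\check u_2=q$ and $(c+w)\check u_1+(c-w)\check u_2=cq+wv/\varepsilon$. By (5) and (11), in the strip $|\operatorname{Im}\xi|\le\rho$,
$$(1+T_{1*})\check u_1+(1+T_{2*})\check u_2-\mu h=(1+P)q-P(wv)'-\mu f+O(\varepsilon\|y\|_\rho).$$
The right side equals $-s+O(\varepsilon\|y\|_\rho)$. We also have $\|T_{j*}\check u_j\|_{\rho+\sigma}\le C\varepsilon^{-1}\|y\|_\rho$.

Thus $u_j=\hat u_j+\check u_j$ and $\mu$ satisfy (15), and they solve (14) with $y+Ey$ in place of $y$. Here $E$ is a linear operator with $\|Ey\|_\rho\le C\varepsilon\|y\|_\rho$. For small $\varepsilon$ we apply the same construction to $(1+E)^{-1}y$, and this solves (14).

Conjugate points $\zeta$ give conjugate sequences $\zeta_k$, so every step preserves reality. The assertion is proved.

**6.** We seek the exact densities in the form $\alpha_1+u_1$ and $\alpha_2-u_2$. For the present we allow the two chord densities to differ by $(2\varepsilon\nu+\mu)h$.

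We first estimate the nonlinear part of $B$. Fix $j$, add $u$ to $\alpha_j$, and put $U=T_{j*}u$ and $\eta=T_j\xi$. Let $b_j(\eta)$ denote the unperturbed length $b$ at the angle $\Theta(\eta)$. By (1), the perturbed length $a$ at the angle $\Theta(\xi)$ is
$$t(\eta)=b_j(\eta)+\frac{T_j'(\xi)}{\Theta'(\xi)}\,U(\eta).$$
This is also the perturbed length $b$ at the angle $\Theta(\hat\eta)$, where
$$\Theta(\hat\eta)=\Theta(\eta)+2\arctan t(\eta)-2\arctan b_j(\eta).$$
Thus $\hat\eta=\eta+\Delta(\eta,U(\eta))$, where $\Delta$ is holomorphic in both arguments and $|\Delta(\eta,U)|\le C|U|$ for small $U$.

Suppose that $\|U\|_{\rho+\sigma}\le c_0\varepsilon$, with a sufficiently small constant $c_0$. Then $|\Delta|<\sigma/2$. By Rouché's theorem, to each $\hat\eta$ with $|\operatorname{Im}\hat\eta|\le\rho$ there corresponds exactly one $\eta$ with $|\eta-\hat\eta|<\sigma/2$. It is a simple root, and depends holomorphically on $\hat\eta$ and $U$. This is where the wider strip in (15) is used.

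The change in the density of $b$ is $\Theta'(\hat\eta)\,[t(\eta)-b_j(\hat\eta)]$. It is therefore a holomorphic function of $U$ on the ball $\|U\|_{\rho+\sigma}<c_0\varepsilon$, and its norm $\|\cdot\|_\rho$ is at most $C\varepsilon$. By (4), its linear term is $U$. So we may write
$$B(\alpha_j+u)=B(\alpha_j)+U+N_j(U).$$
By Cauchy's inequality, the homogeneous term of degree $k\ge2$ in $N_j$ has norm at most $C\varepsilon(c_0\varepsilon)^{-k}$. The associated symmetric $k$-linear form has norm at most $k^k/k!\le3^k$ times this.

Take for $(u_1,u_2,\mu)$ the solution of (14) belonging to an unknown function $y$. In view of (12), our equation becomes
$$y=-\varepsilon^7g-N_1(T_{1*}u_1)+N_2(-T_{2*}u_2).$$
Following Lyapunov, we replace $\varepsilon^7$ by an independent parameter $\lambda$, and leave $\varepsilon$ wherever else it stands. We get
$$y=-\lambda g+\sum_{k\ge2}Q_k(y,\dots,y). \tag{18}$$
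By (15) and the preceding estimate, there is a constant $A\geq 1$, independent of $\varepsilon$, such that in the norm $\|\cdot\|_\rho$
$$\|g\|\le A,\qquad\|Q_k\|\le A\varepsilon\,(A\varepsilon^{-3})^k.$$

Substitute the series
$$y=y_1\lambda+y_2\lambda^2+y_3\lambda^3+\cdots. \tag{19}$$
Then $y_1=-g$, and each later coefficient is a finite sum of values of the forms $Q_k$ on earlier coefficients. All the $y_k$ are real on the real axis. By induction $\|y_k\|_\rho\le Y_k$, where $Y=\sum_{k\geq1} Y_k\lambda^k$ is defined by
$$Y=A\lambda+A\varepsilon\sum_{k\ge2}(A\varepsilon^{-3}Y)^k.$$

Put $z=A\varepsilon^{-3}Y$, $\Lambda=A^2\varepsilon^{-3}\lambda$ and $H=A^2\varepsilon^{-2}$. The majorant equation takes the form
$$z=\Lambda+\frac{Hz^2}{1-z}, \tag{20}$$
and its root which vanishes with $\Lambda$ is
$$z=\frac{2\Lambda}{1+\Lambda+\sqrt{1-2(1+2H)\Lambda+\Lambda^2}}.$$
The zeros of the radicand are positive and exceed $1/(2+4H)$. Hence the series for $z$ converges when
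$$0\le\Lambda\le\frac1{2+4H}, \tag{21}$$
and then $z\le2\Lambda<1$. Under this condition (19) converges absolutely, satisfies (18), and has $\|y\|_\rho\le2A\lambda$.

We now restore $\lambda=\varepsilon^7$. Condition (21) becomes
$$2A^2\varepsilon^4+4A^4\varepsilon^2\le1,$$
which holds for all small $\varepsilon$. It was in order to reach this range that the first terms were computed in no. 4. By (15),
$$\|T_{j*}u_j\|_{\rho+\sigma}=O(\varepsilon^5),\qquad\|u_j\|_{\rho/2}=O(\varepsilon^5),\qquad\mu=O(\varepsilon^7).$$
In particular, the functions $T_{j*}u_j$ lie in the ball on which $N_j$ was constructed.

**7.** From here on, let $a_1,a_2$ denote the functions of $\theta$ whose densities are $\alpha_1+u_1$ and $\alpha_2-u_2$. They are real-analytic. As $\varepsilon\to0$ they tend, with all their derivatives, to the function $a$ of the curve $\Gamma$. They therefore define convex bodies $K_1,K_2$, symmetric about the origin, with analytic boundaries of positive curvature, and with the unit disc in their interiors.

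Let $\varphi(\theta)$ be the function defined by $\varphi\,d\theta=f\,dx$. It does not depend on $\varepsilon$ and is not identically zero. We have proved that
$$a_1-a_2=2\varepsilon\varphi+O(\varepsilon^3),\qquad(a_1+b_1)-(a_2+b_2)=\hat\mu\,\varphi, \tag{22}$$
where $\hat\mu=2\varepsilon\nu+\mu=O(\varepsilon^3)$.

It remains to show that $\hat\mu=0$. Put
$$\Phi(t)=\int_0^{2\pi}|a_1-a_2-t\varphi|\,d\theta.$$
By (22), $\Phi(\hat\mu)=\int|b_1-b_2|\,d\theta$. Hence (3) gives $\Phi(\hat\mu)=\Phi(0)$.

On the other hand, for $|t|\le|\hat\mu|$ the function $a_1-a_2-t\varphi$ equals $2\varepsilon(\varphi+O(\varepsilon^2))$. It is analytic and has finitely many zeros. It has the sign of $\varphi$, except possibly where $|\varphi|\le C\varepsilon^2$. Consequently, for these $t$ and for small $\varepsilon$,
$$\Phi'(t)=-\int_0^{2\pi}\varphi\,\operatorname{sgn}(a_1-a_2-t\varphi)\,d\theta=-\int_0^{2\pi}|\varphi|\,d\theta+O(\varepsilon^2)<0.$$
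It follows that $\hat\mu=0$. Thus $a_1+b_1=a_2+b_2$, and *the two bodies cut equal chords from every tangent to the unit circle.*

By (2) and (22),
$$\operatorname{area}K_1-\operatorname{area}K_2=2\varepsilon\int_0^{2\pi}f\tan(\beta+p)\,dx+O(\varepsilon^3). \tag{23}$$
By (II), this is not zero for small $\varepsilon$. The bodies are therefore distinct, and not even congruent.

Finally, let $R>1$ and $k$ be given. Choose first $n$ and $l$, so that $1/\cos\beta$ is close to $R$. Choose next $p=\delta\cos nx$ with $\delta$ small, and lastly choose $\varepsilon$ small. The radial functions of $K_1$ and $K_2$ are then as close to $R$ in $C^k$ as we wish. This completes the proof of the statement made in no. 1.

**8.** We conclude with a case in which the first approximation can be written in closed form and $\Gamma$ need not be near a circle. Take $n=2$, $l=1$, so that $\beta=\pi/4$. For any $\delta$ with $0<\delta<1$, define $p$ by
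$$\sin2p=\delta\cos2x,\qquad|p|<\frac\pi4.$$
Then $\cos^2(\beta+p)=\frac12(1-\delta\cos2x)$, and $\Gamma$ is the ellipse
$$(1-\delta)X^2+(1+\delta)Y^2=2.$$
We find
$$1-p'^2=\frac{1-\delta^2}{1-\delta^2\cos^22x}>0,\qquad w_-=\sin\Big(2x+\frac\pi4\Big),\qquad w_+=-\delta\cos2x\,\sin\Big(2x+\frac\pi4\Big).$$
The derivatives of $w_-$ and $w_+$ are nonzero multiples of $\cos(2x+\pi/4)$ and $\cos(4x+\pi/4)$. Hence (I) holds, as in no. 3.

The integral in (II) equals
$$\frac{\delta(1-\delta^2)}{\sqrt2}\int_0^{2\pi}\frac{\cos^22x\,dx}{(1-\delta^2\cos^22x)^{3/2}},$$
which is positive. So *each of these ellipses is a limit of pairs of analytic convex curves with equal chords and unequal areas.*

A variation of the radius $r$ at fixed polar angle satisfies $r\dot r\,dx=a\dot a\,d\theta$, since both sides express the area swept out. The two curves therefore have the polar equations
$$r_{1,2}(x)=\sqrt{\frac2{1-\delta\cos2x}}\ \pm\ \varepsilon\,\frac{1-\delta^2}{1-\delta^2\cos^22x}\,\sqrt{\frac{1+\delta\cos2x}2}\,\sin\Big(2x+\frac\pi4\Big)+O(\varepsilon^2).$$

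For $\delta=\frac12$ the ellipse is $X^2+3Y^2=4$. Formula (23) then gives a difference of areas of about $2.30\,\varepsilon$ in the first approximation, while the chords agree exactly. I have not evaluated the constants $A$ and $C$, so the argument gives no numerical bound for the admissible values of $\varepsilon$.
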